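\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}

\title{\textbf{A Density Finite Sums Theorem\\ with Unboundedly Many Summands}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
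\maketitle

\begin{abstract}
\noindent We show that every set $A\subset\N$ of positive upper Banach density has a shift containing all but an arbitrarily small proportion of an IP-set. More precisely, given any $k_1,k_2,\ldots\in\N$, there are a single shift $t$ and infinite sets $B_1,B_2,\ldots$ such that, for every $r$, the set $A-t$ contains every sum formed by taking between $1$ and $k_j$ distinct elements from $B_j$ for each $j\le r$. The case $r=1$ is the density finite sums theorem of Kra, Moreira, Richter, and Robertson. For families of index sets that are closed under filling gaps, we determine exactly when the density version of Hindman's theorem holds. We also treat countable abelian groups, and we show that two natural strengthenings are false.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Infinite sumsets with a single shift}

Given a sequence $b\colon\N\to\N$ and a finite set $F\subset\N$, write $b(F)=\sum_{i\in F}b(i)$. Hindman~\cite{Hin74} proved in 1974 that every finite coloring of $\N$ admits a monochromatic \emph{IP-set}, that is, a set
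\[
\{b(F): F\subset\N \text{ finite and nonempty}\}
\]
with $b$ strictly increasing. Erd\H{o}s asked whether every set of positive density contains a shift of an IP-set, and Straus showed that the answer is no (see~\cite[Section~2.1]{survey}). For instance,
\begin{equation}\label{eq:straus}
\N\setminus\bigcup_{s\ge0}\big(s+2^{s+2}\N\big)
\end{equation}
has lower density at least $1/2$, and it contains no shifted IP-set because an IP-set contains a multiple of every natural number.

The problem is therefore to decide how much of an IP-set can be retained. Let $\FS_k(B)$ denote the set of sums of at least one and at most $k$ distinct elements of $B$. Building on~\cite{MRR,KMRR1,KMRR2}, Kra, Moreira, Richter, and Robertson~\cite{KMRR} proved that if $A\subset\N$ has positive upper Banach density and $k\in\N$, then $\FS_k(B)\subset A-t$ for some infinite set $B$ and some shift $t$. Our main theorem says that this configuration can be continued forever without changing the shift.

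\begin{theorem}\label{thm:main}
Let $A\subset\N$ have positive upper Banach density and let $k_1,k_2,\ldots\in\N$ be arbitrary. There exist $t\in A$ and pairwise disjoint infinite sets $B_1,B_2,\ldots\subset\N$ such that
\[
\FS_{k_1}(B_1)+\FS_{k_2}(B_2)+\dots+\FS_{k_r}(B_r)\subset A-t\qquad\text{for every } r\in\N.
\]
\end{theorem}

Because the numbers $k_j$ may grow as fast as we like, Erd\H{o}s's question has a positive answer up to an arbitrarily small error.

\begin{corollary}\label{cor:most}
Let $A\subset\N$ have positive upper Banach density and let $\varepsilon>0$. There exist $t\in A$ and an IP-set $P$, generated by a sequence whose finite sums are all distinct, such that
\[
\big|P\cap(A-t)\cap[1,N]\big|\ge(1-\varepsilon)\big|P\cap[1,N]\big|\qquad\text{for every } N\in\N.
\]
\end{corollary}

Thus a bound on the number of summands can be traded for a bound on the gaps between their indices. The next theorem shows that any bound on the gaps suffices, and that some bound is needed. We say that a family $\F$ of nonempty finite subsets of $\N$ is \emph{closed under filling gaps} if $F\in\F$ and $F\subset F'\subset\{1,\dots,\max F\}$ imply $F'\in\F$.

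\begin{theorem}\label{thm:gaps}
If $\F$ is closed under filling gaps, then the following are equivalent.
\begin{enumerate}
\item[(i)] For every $A\subset\N$ of positive upper Banach density there are $t\ge0$ and a strictly increasing $b\colon\N\to\N$ with $b(F)\in A-t$ for all $F\in\F$.
\item[(ii)] For every $r\ge0$ there is $g(r)\in\N$ such that every $F\in\F$ with $\max F>r$ has an element in $(r,g(r)]$.
\end{enumerate}
Moreover, (ii) implies (i) for every family $\F$ of nonempty finite subsets of $\N$.
\end{theorem}

One might hope instead to keep a single set $B$ and to allow infinitely many numbers of summands, chosen to suit $A$. This is impossible.

\begin{theorem}\label{thm:lengths}
For every $\varepsilon>0$ there is a set $A\subset\N$ of lower density at least $1-\varepsilon$ with the following property. For every $t\in\Z$ and every infinite $B\subset\N$, there are only finitely many $m$ such that $A-t$ contains all sums of $m$ distinct elements of $B$.
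\end{theorem}

The positive results above are instances of the following criterion, which is valid in countable abelian groups.

\begin{theorem}\label{thm:groups}
Let $G$ be a countably infinite abelian group and $\F$ a family of nonempty finite subsets of $\N$. Suppose there are sets $I_1,I_2,\ldots\subset\N$ and numbers $k_1,k_2,\ldots\in\N$ such that
\begin{enumerate}
\item[(a)] $[G:k_j!\,G]<\infty$ and $|F\cap I_j|\le k_j$ for all $j\in\N$ and $F\in\F$;
\item[(b)] for every $r\ge0$ there is $n\in\N$ such that every $F\in\F$ with $\max F>r$ has an element larger than $r$ in $I_1\cup\dots\cup I_n$.
\end{enumerate}
Then for every $A\subset G$ of positive upper Banach density there are $t\in A$ and an injective $b\colon\N\to G$ with $b(F)\in A-t$ for all $F\in\F$. If $G=\Z$ and $A\subset\N$, then $b$ can be taken positive and strictly increasing.
\end{theorem}

The closest earlier work is that of Hern\'andez, Kousek, and Radi\'c~\cite{HKR}, who were the first to find sums with unboundedly many summands in sets of positive density. Their two main theorems use one infinite set together with a sequence of shifts that depend on the number of summands. They deduce that $A\subset\N$ contains $B_1+\dots+B_r$ for all $r$, with $B_1,B_2,\ldots$ infinite. In that configuration each $B_j$ contributes exactly one summand, so a new shift can be absorbed into it. This is no longer possible in Theorem~\ref{thm:main} once $k_j\ge2$. Both main theorems of~\cite{HKR} follow from our general result, Theorem~\ref{thm:tame}; see Example~\ref{ex:HKR}.

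Ackelsberg, Jamneshan, and Shalom~\cite{AJS} extended the theorem of~\cite{KMRR} to abelian groups with $[G:k!\,G]<\infty$, a condition that is necessary by~\cite{Ack}. This is the case $I_j=\N$, $k_j=k$ of Theorem~\ref{thm:groups}. They, and independently Li and Su~\cite{LS}, also found $B_1+\dots+B_r$ for each fixed $r$ in arbitrary countably infinite abelian groups. The index condition in (a) is vacuous when $k_j=1$, so Theorem~\ref{thm:groups} gives this for all $r$ at once. For the same reason, families satisfying (ii) of Theorem~\ref{thm:gaps} need no assumption on $G$. In another direction, Hern\'andez~\cite{Her} classified the infinite patterns given by finitely many linear forms.

Some questions remain. We do not characterize the families satisfying (i) of Theorem~\ref{thm:gaps} when they are not closed under filling gaps, and we do not treat nonabelian amenable groups. Also, Theorem~\ref{thm:tame} does not cover all the patterns of~\cite{Her}. Theorem~\ref{thm:coefficients} shows that such patterns meet a new obstruction when the number of summands is unbounded.

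\subsection{Outline of the proof of Theorem~\ref{thm:main}}

We choose $t,b(1),b(2),\ldots$ one at a time. At each stage infinitely many sums remain to be placed in $A$. In Section~\ref{sec:tame} we sort them into finitely many classes, labeled by a set $\Psi\subset\Z^n$. After the translation to dynamics in Section~\ref{sec:translation}, each label $v\in\Psi$ carries an open subset $U_v$ of a system $X$. In Section~\ref{sec:sigma} we define a measure $\sigma_\Psi$ on $X^\Psi$, and the inductive hypothesis is that $\prod_vU_v$ has positive measure. Two operations preserve this hypothesis:
\begin{itemize}
\item[(i)] adding any finite number of coordinates to the labels (Section~\ref{sec:add});
\item[(ii)] removing one coordinate, in exchange for choosing a term of $b$ (Section~\ref{sec:choose}).
\end{itemize}
Operation (i) requires no new shift, and this is what allows the pattern to grow indefinitely.

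Several ingredients are adapted from~\cite{KMRR}: the lifting of a measure from a nilpotent factor, the reduction of (i) to multiple recurrence, and the use of uniformity seminorms and an interchange of averages in (ii). Constructing the sequence directly from such a measure, without Erd\H{o}s progressions, follows~\cite{Her,HKR}. The new point is to replace one measure modeled on arithmetic progressions by a compatible family of measures, one for each finite system of linear forms, and to enlarge the system during the construction. The negative results are proved in Section~\ref{sec:obstructions}.

\section{Tame patterns}\label{sec:tame}

Until the end of Section~\ref{sec:choose}, $G$ is a countably infinite abelian group. A vector $v\in\Z^n$ is \emph{nondegenerate} if $\{v\cdot x:x\in G^n\}$ has finite index in $G$. When $G=\Z$, this just means that $v\neq0$.

\begin{definition}\label{def:separated}
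A finite set $P\subset\Z\times\Z^n$ is \emph{separated} if
\begin{enumerate}
\item[(S1)] $v$ is nondegenerate for every $(e,v)\in P$ other than $(1,0)$;
\item[(S2)] $ev'-e'v$ is nondegenerate whenever $(e,v),(e',v')\in P$ are distinct and $e\ne0$.
\end{enumerate}
\end{definition}

A separated set remains separated when $(1,0)$ is added to it.

By a \emph{form} we mean a finitely supported sequence of integers $c=(c_0,c_1,\ldots)$ such that $c_0=1$ and the last nonzero entry is also $1$. We write $\ell(c)$ for the position of the last nonzero entry. The zeroth variable plays the role of the shift.

\begin{definition}\label{def:tame}
A set $\LL$ of forms is \emph{tame} if there are functions $w_1,w_2,\ldots\colon\N\to\Z$ and integers $1\le n_0\le n_1\le\cdots$ such that, for every $r\ge0$, the vectors
\[
v_r(c)=\Big(\sum_{i>r}c_iw_1(i),\ \dots,\ \sum_{i>r}c_iw_{n_r}(i)\Big)\in\Z^{n_r}
\]
have the following properties:
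\begin{enumerate}
\item[(T1)] $v_r(c)\ne0$ for every $c\in\LL$ with $\ell(c)>r$;
\item[(T2)] the set $P_r=\{(c_r,v_r(c)):c\in\LL,\ \ell(c)\ge r\}$ is finite and separated.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:tame}
Let $\LL$ be tame and let $A\subset G$ have positive upper Banach density. There are distinct $b(0),b(1),\ldots\in G$ with $b(0)\in A$ and $\sum_ic_ib(i)\in A$ for all $c\in\LL$. If $G=\Z$ and $A\subset\N$, then $b$ can be taken positive and strictly increasing.
\end{theorem}

\begin{proof}[Proof that Theorem~\ref{thm:tame} implies Theorem~\ref{thm:groups}]
Let $\LL$ consist of the indicator functions of the sets $\{0\}\cup F$ with $F\in\F$. Take $w_j=\one_{I_j}$ and let $n_r$ be given by (b). We may assume that $n_r$ is nondecreasing. Then (T1) holds. The $j$-th entry of $v_r(c)$ lies in $[0,k_j]$, so $P_r$ is finite. By (a), a nonzero vector whose $j$-th entry lies in $[-k_j,k_j]$ for all $j$ is nondegenerate. This gives (S1). It also gives (S2), because there $e=1$ and $e'\in\{0,1\}$, so that $ev'-e'v$ is either $v'\ne0$ or $v'-v\neq0$. Now take $t=b(0)$.
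\end{proof}

\begin{proof}[Proof that Theorem~\ref{thm:groups} implies Theorem~\ref{thm:main}]
Partition $\N$ into infinite sets $I_1,I_2,\ldots$. Let $\F$ consist of the sets $F$ for which there is $R\in\N$ with $F\subset I_1\cup\dots\cup I_R$ and $1\le|F\cap I_j|\le k_j$ for all $j\le R$. Given $r$, choose $n$ with $I_n\cap[1,r]=\varnothing$. Every $F\in\F$ either meets $I_n$ or is contained in $I_1\cup\dots\cup I_{n-1}$, so (b) holds. Now take $B_j=\{b(i):i\in I_j\}$.
\end{proof}

\begin{proof}[Proof that Theorem~\ref{thm:main} implies Corollary~\ref{cor:most}]
Choose $k_j$ with $\sum_j2^{-k_j}<\varepsilon$, and put $e_0=0$ and $e_j=k_1+\dots+k_j$. For $e_{j-1}<i\le e_j$, pick $b(i)\in B_j$ larger than the sum of all earlier terms. The $n$-th smallest element of the resulting IP-set is $b(F)$, where $n=\sum_{i\in F}2^{i-1}$. If $b(F)\notin A-t$, then for some $j$ the set $F$ misses $(e_{j-1},e_j]$ and has an element larger than $e_j$. This means that $n=q2^{e_j}+u$ with $q\ge1$ and $0\le u<2^{e_{j-1}}$. For each $j$ and $L$, at most $2^{-k_j}L$ integers $n\le L$ have this form. Summing over $j$ finishes the proof.
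\end{proof}

\begin{example}\label{ex:HKR}
Let $G=\Z$ and name the variables, in order, $t,x_1,s_1,t_1,x_2,s_2,t_2,\ldots$. Theorem~B of~\cite{HKR} concerns the forms
\[
t+t_k+|F|s_k+\sum_{i\in F}x_i\qquad(k\in\N,\ 1\le|F|\le k).
\]
Take $n_r=2$. Let $(w_1,w_2)$ equal $(0,1)$ at each $x_i$, $(0,-1)$ at each $s_k$, and $(1,0)$ at each $t_k$. Then $v_0(c)=(1,0)$ for all $c$. Since each variable has bounded coefficients, every $P_r$ is finite. A nonempty tail of a form either contains $t_k$ or consists only of variables $x_i$, which gives (T1) and (S1). Coefficients larger than $1$ occur only at the variables $s_k$, and there every $(e,v)\in P_r$ with $e\neq0$ has $v_1=1$. This gives (S2), so the pattern is tame. Theorem~A of~\cite{HKR} concerns the forms $t+t_k+\sum_{i\in F}x_i$ with $k\le|F|\le k+L$, where $L$ is fixed. These are tame by the same argument, with weight $(1,-k)$ at $t_k$.
\end{example}

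\section{Translation to measure preserving systems}\label{sec:translation}

\subsection{Mean values}

A set $A\subset G$ has positive upper Banach density if and only if $\m(A)>0$ for some invariant mean $\m$ on $G$. We say that a bounded function $u$ on a countable abelian group $H$ \emph{has a mean value} if all invariant means on $H$ agree at $u$. The common value is denoted by $\M(u)$ or $\M_h\,u(h)$. This happens precisely when the averages of $u$ converge along every F\o lner sequence. Applying an invariant mean on $H$ and then an invariant mean on $H'$ defines an invariant mean on $H\times H'$, so mean values can be computed by iteration.

\begin{lemma}\label{lem:index}
Let $\phi\colon H'\to H$ be a homomorphism whose image has finite index $D$, and suppose that $u\ge0$ has a mean value on $H$. Then $\m'(u\circ\phi)\le D\,\M(u)$ for every invariant mean $\m'$ on $H'$.
\end{lemma}

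\begin{proof}
If $h_1=0,h_2,\dots,h_D$ represent the cosets of $\phi(H')$, then $f\mapsto\frac1D\sum_i\m'\big(f(h_i+\phi(\cdot))\big)$ is an invariant mean on $H$. Evaluate it at $u$ and keep only the first term.
\end{proof}

A \emph{multiple correlation} on $H$ is a function $h\mapsto\int\prod_{i=1}^nf_i\circ S_i^h\dd\rho$, where $S_1,\dots,S_n$ are commuting actions of $H$ that preserve a probability measure $\rho$ and the $f_i$ are bounded. We use the abelian case of the convergence and recurrence theorems of Austin~\cite{Aus}. The recurrence statement goes back to Furstenberg and Katznelson~\cite{FK}.

\begin{theorem}\label{thm:austin}
Every multiple correlation on a countable abelian group has a mean value. This value is positive if $f_1=\dots=f_n\ge0$ and $\int f_1\dd\rho>0$.
\end{theorem}

\subsection{Nilspace factors}

A \emph{topological system} $(X,T)$ is an action $(T^g)_{g\in G}$ by homeomorphisms of a compact metric space. Together with an ergodic invariant Borel probability measure $\mu$, it forms an \emph{ergodic system}. All functions are real valued. For an ergodic system, $f\in L^\infty(\mu)$, and $s\in\N$, the Host--Kra seminorm is given by
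\[
\|f\|_{U^{s+1}}^{2^{s+1}}=\M_{h\in G^s}\bigg|\int\prod_{\omega\in\{0,1\}^s}f\circ T^{\omega\cdot h}\dd\mu\bigg|^2.
\]
We call $f$ \emph{uniform} if all these seminorms vanish. The following structure theorem is due to Host and Kra~\cite{HK05} for $G=\Z$, in which case $Y_s$ is a pronilsystem, and to Candela and Szegedy~\cite[Theorem~5.11]{CS} in general.

\begin{theorem}\label{thm:structure}
Let $(X,\mu,T)$ be an ergodic system and let $s\in\N$. There are a compact $s$-step nilspace $Y_s$, on which $G$ acts by continuous translations, and a measurable factor map $X\to Y_s$ such that $\E(f\mid Y_s)=0$ implies $\|f\|_{U^{s+1}}=0$ for all $f\in L^\infty(\mu)$.
\end{theorem}

We need only two standard properties of the topological system $(Y_s,T)$; see~\cite{Can}. First, it is a finite tower of compact abelian group extensions of a point, and hence is distal. Second, its set of cubes $Q_s\subset Y_s^{\{0,1\}^{s+1}}$ is closed, contains the constant configurations, is preserved when $T^g$ is applied on a face of codimension one, and has the property that each $q\in Q_s$ is determined by $(q_\omega)_{\omega\ne0}$.

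The next lemma is a form of unique ergodicity, which is classical for $G=\Z$ and was established for general $G$ in~\cite{AJS}. We include a short proof. It uses an idea of Frantzikinakis~\cite{Fra}, who showed that nilsequences can be approximated by multiple correlations.

\begin{lemma}\label{lem:mean}
Let $Y=\prod_{s\in\N}Y_s$, let $y\in Y$, let $\Psi\subset\Z^n$ be finite, and let $f\in C(Y^\Psi)$. Then $x\mapsto f\big((T^{v\cdot x}y)_{v\in\Psi}\big)$ has a mean value on $G^n$.
\end{lemma}

\begin{proof}
Fix $s$ and $\phi\in C(Y_s)$. For $q\in Q_s$, the value $\phi(q_0)$ depends continuously on $(q_\omega)_{\omega\neq0}$, by compactness. It is therefore a uniform limit on $Q_s$ of linear combinations of products $\prod_{\omega\ne0}\phi_\omega(q_\omega)$ with $\phi_\omega\in C(Y_s)$.

Let $S_i^g$ apply $T^g$ on the face $\{\omega_i=1\}$. These commuting actions preserve the nonempty compact set $\{q\in Q_s:q_0=y_s\}$, and so they preserve some probability measure $\rho$ on it. Evaluate the approximation above at the cube $(T^gq_\omega)_\omega$ and integrate with respect to $\rho$. This shows that $g\mapsto\phi(T^gy_s)$ is a uniform limit of linear combinations of functions
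\[
g\mapsto\int\prod_{\omega\ne0}\phi_\omega(T^gq_\omega)\dd\rho(q).
\]
These are multiple correlations, since $T^gq_\omega=(S_i^gq)_\omega$ whenever $\omega_i=1$. Multiple correlations are closed under products and under composition with homomorphisms. The lemma now follows from Theorem~\ref{thm:austin} and the Stone--Weierstrass theorem.
\end{proof}

\subsection{A correspondence principle}

The use of distality in the following proof comes from Host and Kra~\cite{HK09}; see also~\cite[Section~5]{KMRR1}.

\begin{proposition}\label{prop:corr}
Let $A\subset G$ have positive upper Banach density. There exist an ergodic system $(X,\mu,T)$, a point $a\in X$, a clopen set $E\subset X$, an invariant mean $\m$ on $G$, and a continuous equivariant map $\pi\colon X\to Y$ to a system as in Lemma~\ref{lem:mean}, such that
\begin{enumerate}
\item[(i)] $A=\{g\in G:T^ga\in E\}$ and $\mu(E)>0$;
\item[(ii)] $\m_g\,f(T^ga)=\int f\dd\mu$ for all $f\in C(X)$;
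\item[(iii)] every $f\in L^\infty(\mu)$ with $\E(f\mid Y)=0$ is uniform.
\end{enumerate}
If $G=\Z$ and $A\subset\N$, then $\m(\N)=1$.
\end{proposition}

\begin{proof}
Let $X_0\subset\{0,1\}^G$ be the orbit closure of $a_0=\one_A$ under the shift, and let $E_0=\{x\in X_0:x(0)=1\}$. An invariant mean that is positive on $A$ yields an invariant measure that is positive on $E_0$. By the ergodic decomposition, there is an ergodic measure $\mu_0$ on $X_0$ with $\mu_0(E_0)>0$. Theorem~\ref{thm:structure} gives a measurable equivariant map from $X_0$ to $Y=\prod_sY_s$. Let $X=X_0\times Y$, let $\mu$ be the lift of $\mu_0$ to the graph of this map, let $\pi$ be the second projection, and let $E=E_0\times Y$. Then $\mu$ is ergodic and (iii) holds.

By ergodicity, some point $(x,y')$ has an orbit closure containing the support of $\mu$. Choose an ultrafilter $p$ on $G$ with $\lim_{g\to p}T^ga_0=x$. Since $Y$ is distal, the map $y\mapsto\lim_{g\to p}T^gy$ is a bijection, and so it sends some $y$ to $y'$. Put $a=(a_0,y)$. Then (i) holds and the orbit closure of $a$ contains the support of $\mu$. Consequently $(f(T^ga))_{g\in G}\mapsto\int f\dd\mu$ is a well defined invariant functional of norm one on a subspace of $\ell^\infty(G)$ containing the constants. By the Hahn--Banach and Markov--Kakutani theorems it extends to an invariant mean $\m$, giving (ii).

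Finally, suppose that $A\subset\N\subset\Z$. Restricting $\m$ to $\Z\setminus\N$ in (ii) produces an invariant measure $\mu'\le\mu$ with $\mu'(E)=0$. By ergodicity $\mu'$ is a multiple of $\mu$, so $\mu'=0$ and $\m(\N)=1$.
\end{proof}

We fix these objects until the end of Section~\ref{sec:choose}. Write $\nu=\pi\mu$ and let $\mu=\int\mu_y\dd\nu(y)$ be the disintegration of $\mu$ over $Y$.

\section{Constructing a family of measures}\label{sec:sigma}

\subsection{A motivating example}

Suppose that $T$ is the rotation of $\T$ by an irrational $\alpha$ and that $a=0$. For a finite set $\Psi\subset\Z^n\setminus\{0\}$, the measure $\sigma_\Psi$ defined below is the distribution of $(v\cdot\beta)_{v\in\Psi}$, where $\beta$ is uniform in $\T^n$. Suppose that, with positive probability, $v\cdot\beta\in U_v$ for all $v\in\Psi$. By continuity of translation in $L^1$, the same is true of the stronger conditions $v\cdot\beta+\theta\cdot\beta'\in U_v$, for any finite set of integer vectors $\theta$, provided the new parameter $\beta'$ is small. So parameters can always be added. By equidistribution, a parameter can also be replaced by $d\alpha$ for a suitable integer $d$. We show that both operations have counterparts in every system.

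\subsection{Constructing the measures $\sigma_\Psi$}

\begin{definition}\label{def:sigma}
Let $\Psi\subset\Z^n$ be a finite set of nondegenerate vectors. Define probability measures $\xi_\Psi$ on $Y^\Psi$ and $\sigma_\Psi$ on $X^\Psi$ by
\[
\int f\dd\xi_\Psi=\M_{x\in G^n}\,f\big((T^{v\cdot x}\pi a)_{v\in\Psi}\big)\quad\text{for } f\in C(Y^\Psi),
\qquad
\sigma_\Psi=\int\bigotimes_{v\in\Psi}\mu_{y_v}\dd\xi_\Psi(y).
\]
\end{definition}

The mean value exists by Lemma~\ref{lem:mean}. Proposition~\ref{prop:corr}(ii) gives $\xi_{\{1\}}=\nu$. By Lemma~\ref{lem:index}, every marginal of $\xi_\Psi$ is then at most a constant multiple of $\nu$. Hence $\sigma_\Psi$ is well defined, its marginals are at most a constant multiple of $\mu$, and $\sigma_{\{1\}}=\mu$. Three further properties follow from the definition.
\begin{itemize}
\item Both measures are invariant under the action $R^u=(T^{v\cdot u})_{v\in\Psi}$ of $u\in G^n$.
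\item If $\Psi'\subset\Psi$, then $\sigma_{\Psi'}$ is the projection of $\sigma_\Psi$ to $X^{\Psi'}$.
\item If $L\in\mathrm{GL}_n(\Z)$, then $\sigma_{L\Psi}$ is $\sigma_\Psi$ with its coordinates relabeled by $L$.
\end{itemize}

We repeatedly use the following \emph{approximation argument}. Suppose that $k$ functions on $Y$, bounded by $1$, are evaluated at random points whose distributions are each at most $C\nu$. Replace each function by a continuous one that is bounded by $1$ and lies within $\delta$ of it in $L^1(\nu)$. Then the expectation of the product changes by at most $kC\delta$. Since $\nu$ is invariant, the same bound holds when the points are moved by arbitrary elements of $G$.

\subsection{Ingredients in the proof of Theorem~\ref{thm:tame}}

The two operations are provided by the following theorems.

\begin{theorem}\label{thm:add}
Let $\Psi\subset\Z^n$ and $\Theta\subset\Z^{n'}$ be finite and nonempty, with every $v\in\Psi$ nondegenerate. If the Borel sets $U_v\subset X$ satisfy $\sigma_\Psi\big(\prod_{v\in\Psi}U_v\big)>0$, then
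\[
\sigma_{\Psi\times\Theta}\Big(\prod_{(v,\theta)\in\Psi\times\Theta}U_v\Big)>0.
\]
\end{theorem}

\begin{theorem}\label{thm:choose}
Let $P\subset\Z\times\Z^n$ be a separated set containing $(1,0)$, and let $\Psi=\{v\neq0:(e,v)\in P\text{ for some }e\}$. For $d\in G$, define $J_d\colon X^\Psi\to X^P$ by
\[
(J_dx)_{(1,0)}=T^da,\qquad (J_dx)_{(e,v)}=T^{ed}x_v\quad(v\neq0).
\]
Then for every $f\in C(X^P)$,
\begin{equation}\label{eq:choose}
\int f\dd\sigma_P=\m_d\int f\circ J_d\dd\sigma_\Psi.
\end{equation}
\end{theorem}

\begin{proof}[Proof that Theorems~\ref{thm:add} and~\ref{thm:choose} imply Theorem~\ref{thm:tame}]
Adding the form $(1,0,0,\ldots)$ to $\LL$ preserves tameness and accounts for the requirement $b(0)\in A$. Set $n_{-1}=1$ and $v_{-1}(c)=1$ for all $c\in\LL$. For $r\ge-1$, let
\[
\Psi_r=\{v_r(c):c\in\LL,\ \ell(c)>r\},
\]
which is a finite set of nondegenerate vectors. Once $b(0),\dots,b(r)$ have been chosen, define for $v\in\Psi_r$
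\[
E_{r,v}=\bigcap\big\{T^{-(c_0b(0)+\dots+c_rb(r))}E:\ c\in\LL,\ \ell(c)>r,\ v_r(c)=v\big\}.
\]
By (T2) each $c_i$ takes finitely many values on $\LL$, so this set is clopen. We choose the terms of $b$ inductively so that
\begin{equation}\label{eq:invariant}
\sigma_{\Psi_r}\Big(\prod_{v\in\Psi_r}E_{r,v}\Big)>0
\end{equation}
and so that $\sum_ic_ib(i)\in A$ for all $c\in\LL$ with $\ell(c)=r$. For $r=-1$, condition~\eqref{eq:invariant} says that $\mu(E)>0$. If some $\Psi_r$ is empty, then no conditions remain and the later terms can be chosen freely.

Let $r\ge0$ and suppose that~\eqref{eq:invariant} holds for $r-1$. Let $L\in\mathrm{GL}_{1+n_r}(\Z)$ be the identity if $r=0$, and otherwise let
\[
L(e,v)=\big(v_1+ew_1(r),\ \dots,\ v_{n_r}+ew_{n_r}(r),\ e\big).
\]
Write $\bar p$ for the vector formed by the first $n_{r-1}$ entries of $Lp$. If $p=(c_r,v_r(c))$, then $\bar p=v_{r-1}(c)$. Hence $LP_r\subset\Psi_{r-1}\times\Theta$ for some finite set $\Theta$. For $p\in P_r$, put $U_p=E_{r-1,\bar p}$. Let $P=P_r\cup\{(1,0)\}$, and put $U_{(1,0)}=X$ if $(1,0)\notin P_r$. Theorem~\ref{thm:add} and the last two properties listed after Definition~\ref{def:sigma} give
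\[
\sigma_P\Big(\prod_{p\in P}U_p\Big)>0.
\]
Apply Theorem~\ref{thm:choose} to the indicator function of this clopen set, noting that $\Psi=\Psi_r$ by (T1). We obtain a set of $d\in G$, of positive $\m$-measure, for which
\begin{equation}\label{eq:good}
T^da\in U_{(1,0)}\qquad\text{and}\qquad
\sigma_{\Psi_r}\Big(\prod_{v\in\Psi_r}\ \bigcap_{e:(e,v)\in P}T^{-ed}U_{(e,v)}\Big)>0.
\end{equation}
Finite sets are $\m$-null, so we may take $b(r)$ to be such a $d$ that differs from all earlier terms. If $A\subset\N\subset\Z$, then $\m(\N)=1$ and we may take it positive and larger than all earlier terms.

For $c\in\LL$ with $\ell(c)\ge r$, we have $U_{(c_r,v_r(c))}\subset T^{-(c_0b(0)+\dots+c_{r-1}b(r-1))}E$. If $\ell(c)=r$, then $(c_r,v_r(c))=(1,0)$, and the first part of~\eqref{eq:good} gives $\sum_ic_ib(i)\in A$. For the forms with $\ell(c)>r$, the same inclusion shows that the $v$-th factor in the second part of~\eqref{eq:good} is contained in $E_{r,v}$. This proves~\eqref{eq:invariant} and completes the induction.
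\end{proof}

\section{Proof of Theorem~\ref{thm:add}}\label{sec:add}

We follow the method of~\cite[Section~6.2]{KMRR}. Let $g_v=\E(\one_{U_v}\mid Y)$, taken with values in $[0,1]$, and let $g=\bigotimes_{v\in\Psi}g_v$. By hypothesis, $\int g\dd\xi_\Psi>0$.

Let $q$ be the product, over $v\in\Psi$, of the greatest common divisor of the entries of $v$. Since every $v$ is nondegenerate, $D=[G:qG]^{n'}$ is finite. We claim that
\begin{equation}\label{eq:add}
\M_{z\in G^{n'}}\int\prod_{v,\theta}g_v\big(T^{q\theta\cdot z}y_v\big)\dd\xi_\Psi(y)
\le D\int\prod_{v,\theta}g_v\big(y_{(v,\theta)}\big)\dd\xi_{\Psi\times\Theta}(y),
\end{equation}
where the products range over $\Psi\times\Theta$. If the $g_v$ are continuous, then by Lemma~\ref{lem:mean} the left side is the mean value of
\[
(x,z)\mapsto\prod_{v,\theta}g_v\big(T^{v\cdot x+q\theta\cdot z}\pi a\big),
\]
and~\eqref{eq:add} is Lemma~\ref{lem:index} for the homomorphism $(x,z)\mapsto(x,qz)$. The general case follows by the approximation argument. The integral on the right side of~\eqref{eq:add} is the measure in the conclusion of the theorem, so it suffices to show that the left side is positive.

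For each $v\in\Psi$, choose $u_v\in\Z^n$ with $v\cdot u_v=q$. For $h\in G$, write $u_vh\in G^n$ for the vector of the corresponding multiples of $h$. Then
\[
S_{v,\theta}^z=R^{u_v(\theta\cdot z)}
\]
defines commuting actions of $G^{n'}$ that preserve $\xi_\Psi$. The $v$-th coordinate of $S_{v,\theta}^zy$ is $T^{q\theta\cdot z}y_v$, and so $g_v(T^{q\theta\cdot z}y_v)\ge g(S_{v,\theta}^zy)$. The left side of~\eqref{eq:add} is therefore at least
\[
\M_{z\in G^{n'}}\int\prod_{v,\theta}g\circ S_{v,\theta}^z\dd\xi_\Psi,
\]
which is positive by Theorem~\ref{thm:austin}.\qed

\section{Proof of Theorem~\ref{thm:choose}}\label{sec:choose}

\subsection{Removing uniform functions}

\begin{lemma}\label{lem:uniform}
Let $s\ge1$ and $p_0,\dots,p_s\in\Z^N$. Suppose that
\[
H_j=\{p_0\cdot u:u\in G^N,\ p_j\cdot u=0\}
\]
has finite index in $G$ for $1\le j\le s$. Let $\tau$ be a probability measure on $X^{s+1}$ that is invariant under $T^{p_0\cdot u}\times\dots\times T^{p_s\cdot u}$ for all $u\in G^N$, and whose marginals are at most $C\mu$. If $f_0,\dots,f_s$ are bounded Borel functions and $f_0$ is uniform, then $\int f_0\otimes\dots\otimes f_s\dd\tau=0$.
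\end{lemma}

\begin{proof}
Call the integral $I$, and assume that $|f_j|\le1$ for all $j$. Let $H=H_1\cap\dots\cap H_s$. For $h\in H$ and $1\le j\le s$, choose $u_j(h)\in G^N$ with $p_0\cdot u_j(h)=h$ and $p_j\cdot u_j(h)=0$. Let $\Phi\subset H$ be finite and nonempty. Invariance under $u=u_1(h_1)+\dots+u_s(h_s)$ gives
\[
I=\int\frac1{|\Phi|^s}\sum_{h\in\Phi^s}f_0\big(T^{h_1+\dots+h_s}x_0\big)\prod_{j=1}^s\phi_j(x,h)\dd\tau(x),
\]
where $\phi_j(x,h)=f_j(T^{p_j\cdot u}x_j)$ is bounded by $1$ and does not depend on $h_j$. Apply the Cauchy--Schwarz inequality $s$ times, once to remove each $\phi_j$. This bounds the $2^s$-th power of the integrand by
\[
\frac1{|\Phi|^{2s}}\sum_{h^0,h^1\in\Phi^s}\ \prod_{\omega\in\{0,1\}^s}f_0\big(T^{h_1^{\omega_1}+\dots+h_s^{\omega_s}}x_0\big),
\]
which is a nonnegative function of $x_0$ alone. By Jensen's inequality and the bound on the marginals,
\[
|I|^{2^s}\le\frac{C}{|\Phi|^{2s}}\sum_{h^0,h^1\in\Phi^s}\Delta(h^1-h^0),
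\qquad\text{where}\quad
\Delta(h)=\int\prod_{\omega\in\{0,1\}^s}f_0\circ T^{\omega\cdot h}\dd\mu.
\]
Let $\Phi$ run through a F\o lner sequence in $H$. Any weak$^*$ limit point of the resulting averages is an invariant mean $\m'$ on $H^s$, and $|I|^{2^s}\le C\,\m'(\Delta^2)^{1/2}$. Since $f_0$ is uniform, $\Delta^2$ has mean value zero on $G^s$. Lemma~\ref{lem:index} now gives $\m'(\Delta^2)=0$.
\end{proof}

\subsection{Identifying the averaged measure}

\begin{proof}[Proof of Theorem~\ref{thm:choose}]
If $P=\{(1,0)\}$, the claim is Proposition~\ref{prop:corr}(ii), so assume that $|P|\ge2$. The right side of~\eqref{eq:choose} defines a probability measure $\tau$ on $X^P$. Its marginal at $(1,0)$ is $\mu$, again by Proposition~\ref{prop:corr}(ii). Its other marginals are at most a constant multiple of $\mu$, because those of $\sigma_\Psi$ are. The invariance of $\m$ and of $\sigma_\Psi$ shows that $\tau$ is invariant under $(T^{p\cdot u})_{p\in P}$ for all $u\in G\times G^n$.

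Fix $f_p\in C(X)$ with $|f_p|\le1$ and put $g_p=\E(f_p\mid Y)$. It suffices to prove that
\[
\int\bigotimes_{p\in P}f_p\dd\tau=\int\bigotimes_{p\in P}g_p\dd\xi_P.
\]
Let $P'=\{(e,v)\in P:e\ne0\}$. Take $p=(e,v)\in P'$ and any other $p'=(e',v')\in P$. For $x\in G^n$, the element $u=(v'\cdot x,-e'x)$ satisfies
\[
p'\cdot u=0\qquad\text{and}\qquad p\cdot u=(ev'-e'v)\cdot x.
\]
By (S2), Lemma~\ref{lem:uniform} therefore applies with $p_0=p$. As $f_p-g_p\circ\pi$ is uniform, we may replace $f_p$ by $g_p\circ\pi$ for each $p\in P'$ in turn. We are left with proving
\begin{equation}\label{eq:reduced}
\int\prod_{p\in P'}g_p(\pi x_p)\prod_{p\in P\setminus P'}f_p(x_p)\dd\tau(x)=\int\bigotimes_{p\in P}g_p\dd\xi_P.
\end{equation}

By the approximation argument, it is enough to prove~\eqref{eq:reduced} when the functions $g_p$ with $p\in P'$ are replaced by arbitrary continuous functions on $Y$. The integrand on the left is then continuous, and we can use the definition of $\tau$. For each $v\in\Psi$ there is at most one element $(0,v)$ of $P\setminus P'$, and the remaining factors depend on $x_v$ only through $\pi x_v$. Integrating against $\bigotimes_v\mu_{y_v}$ therefore turns each $f_{(0,v)}$ into $g_{(0,v)}$. Thus the left side of~\eqref{eq:reduced} equals
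\begin{equation}\label{eq:last}
\m_d\int\prod_{(e,v)\in P}g_{(e,v)}\big(T^{ed}y_v\big)\dd\xi_\Psi(y),
\end{equation}
where $y_0$ stands for $\pi a$. To show that~\eqref{eq:last} equals $\int\bigotimes_pg_p\dd\xi_P$, we may assume, by a second approximation, that the functions $g_{(0,v)}$ are also continuous. Then~\eqref{eq:last} is an iterated mean of
\[
(d,x)\mapsto\prod_{(e,v)\in P}g_{(e,v)}\big(T^{ed+v\cdot x}\pi a\big).
\]
This function has a mean value on $G\times G^n$ by Lemma~\ref{lem:mean}, and that value is $\int\bigotimes_pg_p\dd\xi_P$ by definition.
\end{proof}

This completes the proofs of Theorems~\ref{thm:tame}, \ref{thm:groups}, and~\ref{thm:main}, and of Corollary~\ref{cor:most}.

\section{Obstructions to further extensions}\label{sec:obstructions}

\subsection{Proof of Theorem~\ref{thm:gaps}}

If (ii) holds, then Theorem~\ref{thm:groups} with $I_j=\{j\}$ and $k_j=1$ gives (i). This does not use the assumption that $\F$ is closed under filling gaps.

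Suppose that (ii) fails for some $r$. Then there are $F_1,F_2,\ldots\in\F$ such that the sets $H_j=F_j\cap(r,\infty)$ are nonempty and $\max H_j<\min H_{j+1}$. For every finite nonempty $J\subset\N$, the set $\{1,\dots,r\}\cup\bigcup_{j\in J}H_j$ is obtained from $F_{\max J}$ by filling gaps, and so it belongs to $\F$. If $t$ and $b$ are as in (i), then $A-(t+b(1)+\dots+b(r))$ contains all finite sums of the sequence $(b(H_j))_{j\in\N}$. This is impossible when $A$ is the set~\eqref{eq:straus}.\qed

\subsection{Proof of Theorem~\ref{thm:lengths}}

Let $\Omega(m)$ be the number of prime factors of $m$, counted with multiplicity, and let
\[
S=\big\{m\ge3:\Omega(m)+\Omega(m-1)\le\tfrac15\log\log m\big\}.
\]
A special case of the bound of Nair and Tenenbaum~\cite{NT} states that
\[
\sum_{2\le m\le N}4^{-\Omega(m)-\Omega(m-1)}\ll N(\log N)^{-3/2}.
\]
Since $\frac15\log4<\frac3{10}$, it follows that $|S\cap[1,N]|\ll N(\log N)^{-6/5}$. Hence $\sum_{m\in S}1/m<\infty$.

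Let $\widehat\Z=\prod_p\Z_p$ carry its Haar measure. For $x\in\widehat\Z$, let $\Omega_N(x)$ be the sum of the $p$-adic valuations of $x$ over the primes $p\le N$. These valuations are independent, with mean and variance $1/p+O(p^{-2})$. By Kolmogorov's strong law and the Borel--Cantelli lemma, almost every $x$ satisfies
\begin{equation}\label{eq:typical}
\frac{\Omega_N(x)}{\log\log N}\to1
\qquad\text{and}\qquad
x\notin m\widehat\Z\ \text{ for all large } m\in S.
\end{equation}
By Egorov's theorem, for each $s\in\Z$ there is a compact set $K_s$ of measure at least $1-\varepsilon2^{-|s|-2}$ on which both statements hold uniformly. The compact set $K=\bigcap_{s\in\Z}(s+K_s)$ has measure greater than $1-\varepsilon$. Define
\[
A=\bigcup_{j\in\N}\big\{n\in[N_j,N_{j+1})\cap\N:n\in K+j!\,\widehat\Z\big\}.
\]
If $N_j$ grows fast enough, then $A$ has lower density at least $1-\varepsilon$. Every limit in $\widehat\Z$ of a sequence of distinct elements of $A$ lies in $K$.

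Suppose that $B\subset\N$ is infinite and that, for infinitely many $m\ge2$, all sums of $m$ distinct elements of $B$ lie in $A-t$. Fix $b\in B$ and an accumulation point $\beta\in\widehat\Z$ of $B$. For each such $m$, both $t+m\beta$ and $t+b+(m-1)\beta$ lie in $K$. Therefore
\[
m\beta\in K_t\qquad\text{and}\qquad(m-1)\beta\in K_{t+b}.
\]
Using one such $m$, we see that $\Omega_N(\beta)\sim\log\log N$. As $m\to\infty$ through such values, the uniformity in~\eqref{eq:typical} gives
\[
\Omega(m)=\Omega_m(m\beta)-\Omega_m(\beta)=o(\log\log m),
\]
and likewise $\Omega(m-1)=o(\log\log m)$. So all large such $m$ belong to $S$. But $m\beta\in K_t\cap m\widehat\Z$, and this set is empty for large $m\in S$, a contradiction.\qed

\subsection{An obstruction to arbitrary coefficients}

It is natural to ask whether (S2) can be dropped. The basic test case is the pattern
\begin{equation}\label{eq:coefficients}
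t+s_1d(1)+\dots+s_{r-1}d(r-1)+d(r)\qquad\big(r\in\N,\ s_i\in\{1,\dots,k\}\big).
\end{equation}
With $w_j=\one_{\{j\}}$ and $n_r=r+1$, it meets every requirement of Definition~\ref{def:tame} except (S2). It contains $k$-term arithmetic progressions, and it contains $t+\FS_k(B)$, where $B$ is the set of partial sums of $d$.

\begin{theorem}\label{thm:coefficients}
There is a set $A\subset\N$ of positive upper Banach density that does not contain the pattern~\eqref{eq:coefficients} with $k=6$ for any $t\in\Z$ and $d\colon\N\to\N$.
\end{theorem}

\begin{proof}
We build a circle extension of a rotation in which the dilations by $2$ and $3$ lift to maps that do not commute.

\emph{The system.} Let $\Sigma$ be the compact dual of the discrete group $\Z[1/6]$, with its Haar measure, and let $\alpha\in\Sigma$ generate a dense subgroup. Let $\Gamma$ be the group generated by $Tz=z+\alpha$, $D_2z=2z$, and $D_3z=3z$. It is solvable and acts essentially freely, preserving the measure. Write $2^{i(\gamma)}3^{j(\gamma)}$ for the linear part of $\gamma\in\Gamma$. Fix an irrational $\kappa\in\T$, and make $\Gamma\times\T$ into a group by setting
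\[
(\gamma,\theta)(\gamma',\theta')=\big(\gamma\gamma',\ \theta+\theta'+i(\gamma)j(\gamma')\kappa\big).
\]
By the theorem of Ornstein and Weiss~\cite{OW}, there is an invariant conull set $\Sigma_0$ on which $\Gamma$ acts freely and has the same orbits as a single invertible transformation $z\mapsto\gamma_zz$. The function $z\mapsto(\gamma_z,0)$ generates a cocycle for this transformation with values in $\Gamma\times\T$. Regarded as a cocycle for $\Gamma$, it has the form $(\gamma,z)\mapsto(\gamma,-\rho(\gamma,z))$, and the cocycle identity reads
\[
\rho(\gamma,\gamma'z)+\rho(\gamma',z)=\rho(\gamma\gamma',z)+i(\gamma)j(\gamma')\kappa.
\]
On $\Sigma_0\times\T$, put $\hat\gamma(z,\theta)=(\gamma z,\theta+\rho(\gamma,z))$, and let $V_\theta$ denote rotation of the second coordinate by $\theta$. Each $\hat\gamma$ commutes with each $V_\theta$, and
\begin{equation}\label{eq:relations}
\hat D_2\hat T=\hat T^2\hat D_2,\qquad \hat D_3\hat T=\hat T^3\hat D_3,\qquad \hat D_2\hat D_3=V_\kappa\hat D_3\hat D_2.
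\end{equation}

\emph{The set.} For $t\in\Z$, use Lusin's theorem to choose a compact set $K_t\subset\Sigma_0$, of measure at least $1-2^{-|t|-4}$, on which every $\rho(\gamma,\cdot)$ is continuous. Let $E_t$ be the product of $K_t$ with a closed arc of length $1-2^{-|t|-4}$. Choose points $z_j\to0$ in $\Sigma_0$ whose orbits under $T$ visit each $K_t$ with frequency equal to its measure. If $N_j$ is large enough, then averaging over the second coordinate yields points $a_{j,t}\in\{z_j\}\times\T$ such that at least half of the integers $n\in[N_j,2N_j]$ satisfy
\[
\hat T^{n-t}a_{j,t}\in E_t\qquad\text{for all } |t|\le j.
\]
Take $N_{j+1}>3N_j$ and let $A$ consist of all these integers, for all $j$. Then $A$ has positive upper Banach density.

\emph{The contradiction.} Suppose that $A$ contains~\eqref{eq:coefficients} with $k=6$, and put $b(i)=d(1)+\dots+d(i)$. For $s\in\{1,\dots,6\}$, let $W_s$ consist of $0$ and all integers
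\[
c_1b(i_1)+\dots+c_nb(i_n)\quad\text{with } i_1<\dots<i_n \text{ and } s+c_l+\dots+c_n\in\{1,\dots,6\}\text{ for all } l\le n.
\]
If $u\in W_1$, then $t+u+b(i)\in A$ for all large $i$. If $u\in W_{s'}$, then $u+(s'-s)b(i)\in W_s$ for all large $i$. Take all limits in $i$ along a fixed nonprincipal ultrafilter, and put
\[
\beta=\lim_ib(i)\alpha,\qquad X_s=\{s\beta\}\times\T,\qquad Z_s=\{x\in X_s\cap E_t:\hat T^ux\in E_t\text{ for all }u\in W_s\}.
\]
Each $Z_s$ is closed. Let $x_i=\hat T^{b(i)}a_{j,t}$, where $j$ is such that $t+b(i)\in[N_j,2N_j]$. For $u\in W_1$ and large $i$, the element $t+u+b(i)$ of $A$ lies in the same interval, so $\hat T^ux_i\in E_t$. Since $z_j\to0$ and $\hat T^u$ is continuous on $E_t$, we get $\lim_ix_i\in Z_1$.

The same continuity shows that, whenever $Z_s$ is nonempty, the map
\[
\tau_{s,s'}\colon X_s\to X_{s'},\qquad \tau_{s,s'}x=\lim_i\hat T^{(s'-s)b(i)}x,
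\]
sends $Z_s$ into $Z_{s'}$. In particular, every $Z_s$ is nonempty. These maps commute with every $V_\theta$. For $x\in X_1$, the points $\hat T^{b(i)}x$ and $\hat T^{2b(i)}x$ lie in $K_t\times\T$, because this holds for $x\in Z_1$. The maps $\hat D_2$ and $\hat D_3$ are continuous on that set, so~\eqref{eq:relations} gives
\[
\hat D_2\tau_{1,3}=\tau_{2,6}\hat D_2\qquad\text{and}\qquad\hat D_3\tau_{1,2}=\tau_{3,6}\hat D_3\qquad\text{on } X_1.
\]
Two maps between the same fibers that commute with all rotations differ by a rotation. Hence there are $\theta,\theta'\in\T$ with $\hat D_2=V_\theta\tau_{1,2}$ and $\hat D_3=V_{\theta'}\tau_{1,3}$ on $X_1$. It follows that, on $X_1$,
\[
\hat D_2\hat D_3=V_{\theta+\theta'}\tau_{2,6}\tau_{1,2}\qquad\text{and}\qquad\hat D_3\hat D_2=V_{\theta+\theta'}\tau_{3,6}\tau_{1,3}.
\]
By~\eqref{eq:relations}, the rotations $\tau_{6,1}\tau_{2,6}\tau_{1,2}$ and $\tau_{6,1}\tau_{3,6}\tau_{1,3}$ of $X_1$ differ by $\kappa$, so one of them is irrational. Both map the nonempty closed set $Z_1$ into itself, and hence $Z_1=X_1$. This is impossible, since $E_t$ contains no full fiber.
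\end{proof}

\end{document}
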